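\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\def\CC{\mathbb C}\def\PP{\mathbb P}\def\ZZ{\mathbb Z}\def\EE{\mathbb E}
\def\Ac{\mathcal A}\def\Dc{\mathcal D}\def\Ec{\mathcal E}\def\Hc{\mathcal H}
\def\Kc{\mathcal K}\def\Lc{\mathcal L}\def\Nc{\mathcal N}\def\Oc{\mathcal O}
\def\Pc{\mathcal P}\def\Sc{\mathcal S}\def\Uc{\mathcal U}\def\Vc{\mathcal V}
\def\ii{\mathrm i}\def\se{\mathsf e}\def\sff{\mathsf f}\def\sx{\mathsf x}
\def\wh{\widehat}\def\ov{\overline}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Pic}{Pic}
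\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title[Generalized homogeneous roofs]{Generalized homogeneous roofs: quantum spectra and semiorthogonal decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hyperplane section of a generalized homogeneous roof determines two zero loci, one in each base of its two projective bundle structures. For every such roof, we prove that the derived category of the larger zero locus is generated by a copy of the derived category of the smaller one and by an exceptional collection. The length of the collection is the difference of the Euler characteristics of the two bases. The proof attaches exceptional collections to the spectrum of the Toda lattice and transports them from one contraction of the roof to the other.
\end{abstract}

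\maketitle

\subsection*{Keywords}
14F08 derived categories of sheaves; 14J45 Fano varieties; 14M15 flag manifolds; 14E05 rational and birational maps.

\section{Introduction}

A \emph{generalized homogeneous roof} is a rational homogeneous variety $F$ of Picard rank two whose contractions $h_i:F\to B_i$, $i\in\{1,2\}$, are projective bundles. The notion is due to Fatighenti, Kapustka, Mongardi and Rampazzo \cite{fkmr}, and extends the roofs of Kanemitsu \cite{kan}. Let the fibers of $h_i$ be $\PP^{r_i-1}$, with $r_1\geq r_2$. A section $S$ of $\Oc(1,1)$ defines zero loci $Y_i=Z(h_{i*}S)\subset B_i$. For general $S$ they have trivial canonical class if $r_1=r_2$. Otherwise $Y_1$ is of general type and $Y_2$ is Fano.

The main theorem of \cite{fkmr} is an embedding $D^b(Y_1)\subset D^b(Y_2)$ for a general section on $F(1,2,n)$, where $Y_1$ is a finite set. In this paper we determine the whole of $D^b(Y_2)$ in terms of $D^b(Y_1)$. For \emph{every} generalized homogeneous roof, and every section whose zero loci have the expected codimension, we prove that there is a semiorthogonal decomposition
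\begin{equation}\label{eq:main}
D^b(Y_2)=\langle D^b(Y_1),E_1,\dots,E_m\rangle,\qquad m=e(B_2)-e(B_1),
\end{equation}
where the $E_j$ are exceptional objects and $e$ is the topological Euler characteristic (Theorem \ref{thm:main}). The zero loci may be singular. The same decomposition holds for the local model of the associated flip (Proposition \ref{prop:flip}).

\subsubsection*{Embeddings and their complements}
The closest earlier result is due to Rampazzo \cite{ram}, who described the complement for $F(1,2,n)$, also in families, by an explicit sequence of mutations. For the flips, Leung and Xie constructed embeddings for $F(1,2,n)$ and for the symplectic flag variety $IF(2,3,6)$, and conjectured them in general \cite{lx1,lx2}. When $r_1=r_2$ one has $m=0$, and \eqref{eq:main} is the homogeneous case of a conjecture of \cite{kr2}; see \cite{kuzg2,kr1,dhkr} for some individual roofs. The emphasis here is on the complement when $r_1>r_2$. An embedding alone does not control it, since a category with the additive invariants of $m$ points need not have a full exceptional collection.

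\subsubsection*{Interaction with quantum cohomology}
Our guide is the expectation that semiorthogonal components are indexed by the eigenvalues of quantum multiplication by $c_1$, and mutate when these eigenvalues braid. It goes back to Dubrovin \cite{dub} and Kontsevich; see \cite{ggi,ks,nmmp}. That loops in the quantum parameters should act by line bundles is Iritani's Galois action \cite{iri}, used together with exceptional collections in \cite{hkls}. We prove the categorical statements of this kind that we need. The spectra come from the Toda lattice \cite{gk,kim,kos,rie}, and the formulas for bundles are modelled on \cite{ik}, but no Gromov--Witten theory enters the proofs.

\section{Construction}

We work over $\CC$. Functors are derived, and pullbacks are often omitted.

\subsection{Roofs and their local models}\label{sec:roofs}
Let $F=G/P$, with $G$ semisimple and simply connected, and let $Z$ be the full flag variety of $G$. We identify $\Pic Z$ with the weight lattice. We write $\alpha_i$ for the simple roots, $\omega_i$ for the fundamental weights, $\rho=\sum\omega_i$, and $W$ for the Weyl group. For a set $J$ of nodes, $P_J$ is the parabolic subgroup whose Levi factor has simple roots $J$. We number the nodes so that $\omega_1,\omega_2$ come from $B_1,B_2$. Thus $P=P_I$, where $I$ consists of the other nodes, and $\Lc=\Oc(1,1)$ has class $L=\omega_1+\omega_2$.

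By the classification in \cite{fkmr,lx2}, the components of $I$ are of type $A$ or $C$. Hence there is a chain
\begin{equation}\label{eq:chain}
\emptyset=J_0\subset J_1\subset\dots\subset J_k=I
\end{equation}
in which each step adds one node $j$, and each $G/P_{J_l}\to G/P_{J_{l+1}}$ is a projective bundle with relative hyperplane class $\omega_j$. The steps $I\subset I\cup\{1\}$ and $I\subset I\cup\{2\}$ have the same property.

Put $X_i=\tot((h_{i*}\Lc)^\vee\to B_i)$. The blow-up of its zero section is $\tot(\Lc^{-1}\to F)$. Comparing canonical classes shows that $\omega_{X_1}$ is the pullback of $\Oc_{B_1}(r_1-r_2)$, so it is globally generated.

We compactify a vector bundle $N$ as the stack $[(\tot(N\oplus\Oc)\setminus0)/\CC^*]$, with weight $2$ on $N$ and weight $1$ on $\Oc$. The divisor at infinity has class $\Oc(1)$. We write $\ov X_i$ for this compactification of $X_i$, and $\Pc_V$ for that of $\Lc^{-1}$ over a variety $V$. There are blow-ups $\pi_i:\Pc_F\to\ov X_i$.

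\subsection{Marked configurations}
Let $\Dc$ be the derived category of a smooth projective variety or Deligne--Mumford stack. The braid group acts by mutations on its full exceptional collections, taken up to shifts \cite{bon}. These therefore form a covering of the space of configurations of $\operatorname{rk}K_0(\Dc)$ points in $\CC$. We call a point of this covering a \emph{marking} of the underlying configuration. We use two standard descriptions.

First, a marking attaches an exceptional object to each simple path from a point of the configuration to $+\infty$, and a full exceptional collection to each distinguished system of paths. So it attaches an admissible subcategory to each topological half-plane containing the direction $+\infty$, compatibly with inclusions. If the points are grouped into disjoint discs, or \emph{clusters}, a marking amounts to a semiorthogonal decomposition indexed by the clusters, together with a marking of each cluster by its component.

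Second, suppose that the imaginary parts, or \emph{heights}, of the points are distinct. Then a marking is a flag of admissible subcategories, the \emph{cuts}, attached to the half-planes $\{\im\leq t\}$, with one exceptional step for each point. Continuity means:
\begin{enumerate}
\item[(R)] When two points exchange heights, only the cut between them changes. In the subquotient of rank two, the cut containing the left point and the cut containing the right point form, in this order, an exceptional pair.
\end{enumerate}
It is enough to check (R) at general crossings. We also use this description to mark infinite configurations which are finite in each horizontal strip.

\begin{definition}
Let $u$ be a multivalued holomorphic function on an open subset of $\Pic\otimes\CC^*$, and let $\Delta$ be the locus where two values collide. We say that $u$ is \emph{marked} if there are markings $\EE(\log q)$ of $u(q)$, continuous outside $\Delta$, such that
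\[
\EE(\log q+2\pi\ii\lambda)=\EE(\log q)\otimes\Oc(-\lambda)\qquad\text{for all }\lambda\in\Pic.
\]
\end{definition}

This is a section of a covering of the complement of $\Delta$. It exists as soon as one marking is fixed by the fundamental group. We note two immediate consequences.
\begin{enumerate}
\item[(M1)] If $u$ extends continuously to a point where some coordinates vanish, its distinct values there index a semiorthogonal decomposition. The components are invariant under the line bundles corresponding to these coordinates.
\item[(M2)] If a loop of class $\lambda$ turns a regular $m$-gon of clusters counterclockwise by one step, the components attached to radial paths are of the form $\Nc,\Nc(\lambda),\dots,\Nc((m-1)\lambda)$.
\end{enumerate}

We call a parameter \emph{tame} if it is not in $\Delta$, or if it is a smooth point of $\Delta$ near which the branches through each multiple value are of one of two types:
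\begin{enumerate}
\item[(a)] single-valued branches whose objects are pairwise orthogonal;
\item[(b)] two branches with $(u-u')^2=\eta^3$, where $\eta$ is a local coordinate.
\end{enumerate}

\begin{lemma}\label{lem:node}
Let $u$ be marked. Single-valued branches which meet, with pairwise distinct differentials, over a smooth point of $\Delta$ are of type \textup{(a)}.
\end{lemma}
\begin{proof}
The local monodromy is the full twist of the cluster, which acts as the Serre functor of its component. It fixes each object up to shift, so Serre duality gives orthogonality.
\end{proof}

\begin{lemma}\label{lem:stab}
Let $u$ be marked, and let $u_n\to u$ uniformly near a compact set of tame parameters. Suppose that branches of type \textup{(a)} are limits of single-valued branches, and that pairs of type \textup{(b)} are limits of pairs of type \textup{(b)}. Then for $n\gg0$ the function $u_n$ is marked near the compact set, and general points of its collision locus are tame. Away from $\Delta$, the marking is obtained from that of $u$ by the short isotopy.
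\end{lemma}
\begin{proof}
The short isotopy defines the marking outside a thin tubular neighborhood of $\Delta$. Cover the remainder by finitely many small balls. On each ball the clusters stay apart, so the monodromy of $u_n$ acts on each of them separately. In case (a) it acts by pure braids, which fix an orthogonal collection. In case (b) it acts by powers of the cube of the half twist. This cube is the monodromy of $u$, so it acts trivially. The marking thus extends over each ball, and the extensions agree by uniqueness.
\end{proof}

In our applications, $u_n$ is a function on a smooth finite cover of the parameter space, the covers converge, and $du_n$ is a combination of differentials of parameters with holomorphic coefficients. The hypothesis on (b) then holds. Indeed, at a simple branch point $y^2=\eta$ the derivative $\partial_yu_n$ is divisible by $y$, so $u_n(y)-u_n(-y)$ is divisible by $y^3$.

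\begin{lemma}\label{lem:zariski}
Let $\Delta\subset\CC^n$ be a hypersurface, and let $c:\CC\to\CC^n$ be a general polynomial map whose components have prescribed positive degrees. Then $\pi_1(\CC\setminus c^{-1}\Delta)\to\pi_1(\CC^n\setminus\Delta)$ is surjective.
\end{lemma}
\begin{proof}
For lines this is Zariski's theorem \cite{zar}. The target is finitely generated, so surjectivity persists for polynomial maps close to a general line. The family of punctured curves is topologically locally trivial over a Zariski open set of maps, and the claim follows.
\end{proof}

\section{Spectral analysis: the Toda lattice}

\subsection{The spectral variety}
The torus $T=\Pic Z\otimes\CC^*$ has coordinates $q_i=\alpha_i^\vee(q)$. It is a maximal torus of the adjoint group dual to $G$. Let $\mathfrak h=\Pic Z\otimes\CC$ be its Lie algebra, and let $N^\pm$ be the maximal unipotent subgroups. Fix an invariant form, positive on the real span of the weights, and simple root vectors with $(\se_i,\sff_i)=2/(\alpha_i,\alpha_i)$. Put $\se=\sum\se_i$ and $\sff=\sum\sff_i$. For $p\in\mathfrak h$ write $p_i=(p,\omega_i)$ and $p_L=(p,L)$.

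Let $\CC^*$ act on $Z$ through a general cocharacter of $G$. There is a regular $\xi\in\mathfrak h$, and a labelling of the fixed points by $W$, such that $\Oc(\lambda)$ has weight $(w\xi,\lambda)$ at $w$. The anticanonical weights $k_w=(w\xi,2\rho)$ are distinct.

Let $\Sc$ be the scheme of triples $(p,q,\sigma)$, with $q_i,\sigma\in\CC$, such that
\[
\sx=\sff+p-\textstyle\sum q_i\se_i
\]
has the same invariant polynomials as $\sigma\xi$. The equations are homogeneous for $\deg p=\deg\sigma=1$ and $\deg q_i=2$, and they force $p=0$ when $q=\sigma=0$. Hence $\Sc$ is finite and flat of degree $|W|$ over the space of $(q,\sigma)$. We write $\Sc_\sigma$ for its fibers over $\sigma$. The next lemma is essentially contained in \cite{kos,rie}.

\begin{lemma}\label{lem:toda}
Over $q\in T$, the scheme $\Sc$ and all the $\Sc_\sigma$ are smooth. There is an invertible regular function $z$ on $\Sc|_T$, homogeneous of degree zero, such that
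\begin{equation}\label{eq:dz}
d(p,2\rho)+\sigma\,d\log z=(p,d\log q).
\end{equation}
\end{lemma}
\begin{proof}
Put $h=\sigma\xi$. Choose a representative $\dot w$ of the longest element with $\Ad_{\dot w}(\sff+h)=-\se+h'$, where $h'\in\mathfrak h$. By Kostant's slice theorem there are unique $n^\pm\in N^\pm$, depending algebraically on the point of $\Sc|_T$, such that
\[
\sx=\Ad_{n^+}(\sff+h)=\Ad_{qn^-}(-\se+h').
\]
Then $b=(n^+)^{-1}qn^-\dot w$ centralizes the regular element $\sff+h$, so it lies in $TN^-$. Conversely, the Gauss decomposition of $b\dot w^{-1}$ recovers $\sx$. Thus $\Sc|_T$ is open in the smooth group scheme of these centralizers.

Let $z$ be the value on $b$ of the character $(\xi,\cdot)$. Fix $\sigma$ and pair $db\,b^{-1}$ with $\sff+h$. This gives
\[
\sigma\,d\log z=-d(\sff,\log n^+)+(p,d\log q)-d(\se,\log n^-).
\]
Comparing components in $\mathfrak h$ gives $(\sff,\log n^+)=(p-h,\rho)$ and $(\se,\log n^-)=(p-h',\rho)$. So \eqref{eq:dz} holds for fixed $\sigma$. Scaling by $t$ conjugates $b$ by $t^\rho$. Therefore $z$ has degree zero, and \eqref{eq:dz} also holds on the Euler field.
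\end{proof}

On $\Sc_1|_T$ put $g=(p,2\rho)+\log z$. It is defined modulo $2\pi\ii$, and $dg=(p,d\log q)$. Near $q=0$ its branches are
\begin{equation}\label{eq:gsmall}
g_w=(w\xi,\log q)+\gamma_w+O(q),\qquad w\in W,
\end{equation}
with constants $\gamma_w$.

\subsection{Asymptotics along a $\PP^1$-fibration}
Fix a node $i$, and let $\pi:Z\to Z'=G/P_{\{i\}}$. For $j\neq i$ put $a_j=-\alpha_j^\vee(\alpha_i)$. For a fixed point $x\in Z'$, let $p_j(x)$ and $k_x$ be the weights of $\omega_j$ and of $-K_{Z'}=2\rho-\alpha_i$. The $k_x$ are distinct. Let $m_x^-<m_x^+$ be the weights of $\omega_i$ at the two fixed points $x^-,x^+$ over $x$, and put $n_x=m_x^+-m_x^-$ and $\mu_x=m_x^++m_x^-$. For $|\arg q|\leq\pi$ define
\[
d_n(q)=2\sqrt{n^2+4q}+n\log\frac{\sqrt{n^2+4q}-n}{\sqrt{n^2+4q}+n},\qquad\text{so that}\qquad q\,d_n'(q)=\sqrt{n^2+4q}.
\]
This function is real for $q>0$. On the upper side of the negative axis, it maps $(-n^2/4,0)$ onto $\pi\ii n+\mathbb R_{<0}$, and $(-\infty,-n^2/4]$ onto $\ii[\pi n,\infty)$. It therefore maps the open slit plane onto
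\begin{equation}\label{eq:image}
\{\re>0\}\cup\{|\im|<\pi n\}.
\end{equation}

\begin{lemma}\label{lem:asym}
Let $\epsilon$ be small. Over the region where $|q_j|\max(1,|q_i|)^{a_j/2}\leq\epsilon$ for all $j\neq i$, the variety $\Sc_1$ is a disjoint union of double covers indexed by the points $x$. On these, uniformly in $q_i$,
\[
p_j=p_j(x)+O(\sqrt\epsilon)\quad(j\neq i),\qquad(p,\alpha_i)^2=n_x^2+4q_i+O(\sqrt\epsilon).
\]
For $|\arg q_i|\leq\pi$, the two values of $g$ modulo $2\pi\ii$ are
\begin{equation}\label{eq:gray}
g_x^\pm=\bar g_x\pm\tfrac12\big(d_{n_x}(q_i)+\pi\ii\mu_x\big)+O(\sqrt\epsilon),\qquad
\bar g_x=\sum_{j\neq i}p_j(x)\log\big(q_jq_i^{a_j/2}\big)+\mathrm{const}_x.
\end{equation}
\end{lemma}
\begin{proof}
Put $A=\max(1,|q_i|^{1/2})$. By homogeneity $p=O(A)$. The element $\sx$ is conjugate under $T$ to
\[
\mathsf y+\sum_{j\neq i}\sqrt{q_j}\,(\sff_j-\se_j),\qquad\mathsf y=p+\sqrt{q_i}\,(\sff_i-\se_i).
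\]
Triangularize $\mathsf y$ by a unitary element of the $i$-th $SL_2$, then conjugate by a diagonal element of norm $A^{1/2}$. This turns $\mathsf y$ into $y+O(1)\se_i$ with $y\in\mathfrak h$. The vectors $\se_j,\sff_j$ lie in $SL_2$-modules of dimension $a_j+1$, so the remaining sum becomes $O(\sqrt\epsilon)$. Comparing invariant polynomials shows first that $y$ is bounded, and then that it is within $O(\sqrt\epsilon)$ of $W\xi$. Since $(y,\omega_j)=p_j$ and $(y,\alpha_i)^2=(p,\alpha_i)^2-4q_i$, the estimates follow. The degrees of the covers are read off at $q_j=0$.

Now integrate $dg$ while scaling the $q_j$, $j\neq i$, to zero. Then $g-\sum_{j\neq i}p_j(x)\log q_j$ is within $O(\sqrt\epsilon)$ of its limit. The limit has differential $p_i\,d\log q_i$, where $(p_i-m_x^+)(p_i-m_x^-)=q_i$, and its two values agree modulo $2\pi\ii$ at the branch point. As $\mu_x=\sum a_jp_j(x)$, this gives \eqref{eq:gray}.
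\end{proof}

\subsection{An algebraic spectrum}
Let $\CC^*$ act on $\CC^M$ with weight one, and let $\chi$ be the character of weight one. Put $\wh Z=(Z\times(\CC^M\setminus0))/\CC^*$, and define $\wh Z'$ likewise. Then $\wh Z$ is a $Z$-bundle over $\PP^{M-1}$, and $\chi$ is the hyperplane class of the base. Let $q_0$ be the coordinate corresponding to $\chi$. We call \emph{spectrum of $\wh Z$} the function
\begin{equation}\label{eq:hat}
u=(p,2\rho)+M\sigma\quad\text{on}\quad\{\sigma^M=q_0z\},\qquad\text{for which}\quad du=(p,d\log q)+\sigma\,d\log q_0.
\end{equation}
It is homogeneous of degree one, with $\deg q_0=M$.

Write $z=z'/\mathsf m$, where $z'$ is a homogeneous polynomial and $\mathsf m$ is a monomial in the $q_i$, and take $M>\deg z'$. In the coordinates $q_i$ and $q_0'=q_0/\mathsf m$, the cover \eqref{eq:hat} extends to a finite flat cover of affine space. Its degree is $M|W|=\operatorname{rk}K_0(\wh Z)$.

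\section{Exceptional collections and window categories}

\subsection{Setup and general strategy}
The proof of \eqref{eq:main} has three parts.
\begin{enumerate}
\item[$\circ$] In this section we mark the spectrum of $\wh Z$. We do so by hand, using windows, along a curve which stays in the regions of \eqref{eq:gsmall} and \eqref{eq:gray}. Lemma \ref{lem:zariski} extends the marking everywhere.
\item[$\circ$] In Section \ref{sec:bundle}, a second use of Lemma \ref{lem:zariski} passes from $\wh Z$ to $\Pc_{\wh Z}$. We then restrict to a fiber over $\PP^{M-1}$.
\item[$\circ$] In Sections \ref{sec:degenerate} and \ref{sec:potential} we recognize $D^b(\ov X_1)$ and $D^b(\ov X_2)$ as clusters, show that they differ by simple points of the spectrum, and pass to the zero loci.
\end{enumerate}

\subsection{Cuts defined by weights}
Let $V$ be $Z$ or $Z'$, and put $\Vc=[V\times\CC^M/\CC^*]$. For a fixed point $w\in V$, let $V_w^+$ and $V_w^-$ be the closures of the Bia\l ynicki-Birula cells whose tangent weights at $w$ are positive and negative respectively. Write $w\preceq w'$ if $V_w^+\cap V_{w'}^-\neq\emptyset$. This is a Bruhat order. Along it the weights of nef line bundles decrease, strictly so for ample ones.

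For an integer-valued function $c$ on the fixed points, let $\Uc_c\subset D^b(\Vc)$ consist of the objects whose derived fiber at each $(w,0)$ has weights at most $c_w$. We write $1_w$ for the indicator function of $w$.

\begin{lemma}\label{lem:weights}
The category $\Uc_c$ is admissible, and $\Uc_{c+1_w}=\langle\Uc_c,A_w^c\rangle=\langle C_w^c,\Uc_c\rangle$ with exceptional objects $A_w^c,C_w^c$. For an equivariant vector bundle $\Ec$, the space $\Hom^\bullet(A_w^b,C_{w'}^c\otimes\Ec)$ vanishes unless $w\preceq w'$. For $w=w'$ it is, up to shift, the part of weight $b_w-c_w$ of $\Ec_w$.
\end{lemma}
\begin{proof}
We use \cite[Theorem 2.10 and Amplification 2.11]{hl}. For a closed union of cells, it gives a decomposition into objects supported there with low weights, a window, and objects supported there with high weights. The window restricts isomorphically to the open complement. It is defined by an interval of weights at each fixed point concerned, whose length is the absolute weight of the determinant of the normal space to the cell.

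The cells with closures $V_w^+\times\CC^M$ cover $\Vc$, and those with closures $V_w^-\times0$ cover $V\times0$. Call the respective lengths $\eta_w$ and $\eta'_w$. The two decompositions show that $\Uc_c$ is admissible, and that
\begin{equation}\label{eq:orth}
{}^\perp\Uc_c=\{\text{weights}>c-\eta\},\qquad\Uc_c^\perp=\{\text{support in }V\times0,\ \text{weights}>c-\eta'\}.
\end{equation}
An object of $\Uc_{c+1_w}\cap{}^\perp\Uc_c$ lies in a window at every fixed point except $w$. It therefore vanishes outside $V_w^+\times\CC^M$, and this category is unchanged by removing the boundary of the cell of $w$. After the removal it is generated by a twist of the structure sheaf of the cell, which is exceptional. This gives $A_w^c$. The same argument gives $C_w^c$, supported on $V_w^-\times0$.

The vanishing follows from the supports. For $w=w'$ the supports meet transversally in the single point $(w,0)$. The weight is fixed by $\Hom^\bullet(A_w^c,C_w^c)\neq0$.
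\end{proof}

Since $\Hom^\bullet(A_w^c,C_{w'}^c)$ computes morphisms modulo $\Uc_c$, we obtain the following. Take a configuration of points labelled $(w,j)$, $j\in\ZZ$, with heights increasing in $j$. Suppose that for $w\prec w'$ the points of $w$ lie to the left of those of $w'$. Let $c_w(t)$ be the largest $j$ of height at most $t$. Then the cuts $\Uc_{c(t)}$ satisfy (R). We call this the \emph{weight marking}.

Return to $\pi:Z\to Z'$. In the rest of this section $\Oc(1)=\Oc(\omega_i)$ and $\Ec=\pi_*\Oc(1)$. For functions $b,c$ on the fixed points of $Z'$, consider the admissible subcategory
\[
\Uc(b,c)=\langle\pi^*\Uc_b\otimes\Oc(-1),\ \pi^*\Uc_c\rangle.
\]
Increasing $b_x$ or $c_x$ by one adds an exceptional step, which we call $(-,x)$ or $(+,x)$ respectively.

\begin{lemma}\label{lem:chart}
\begin{enumerate}
\item Modulo $\Uc(b,c)$, there are no morphisms from the step $(\varepsilon,x)$ to the step $(\varepsilon',x')$ unless $\varepsilon\leq\varepsilon'$ and $x\preceq x'$. The morphisms from $(-,x)$ to $(+,x)$ have total dimension one if $b_x-c_x=m_x^\pm$, and vanish otherwise.
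\item If $m^-\leq b-c\leq m^+$, then $\Uc(b,c)$ is the category of objects with weights at most $c_x$ at $x^+$ and at most $b_x-m_x^-$ at $x^-$.
\item If $b-c\geq m^+$, then $\Uc(b,c)=\Uc(c+\mu,b)\otimes\Oc(-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By semiorthogonality, the morphisms in (1) between steps of equal sign are those computed on $Z'$. Those from $+$ to $-$ vanish. Those from $(-,x)$ to $(+,x')$ are $\Hom^\bullet(A_x^b,C_{x'}^c\otimes\Ec)$. So (1) follows from Lemma \ref{lem:weights}.

An object $E$ lies in $\Uc(b,c)$ exactly when $\pi_*E\in\Uc_c$ and $\pi_*(E(-1))\otimes\det\Ec\in\Uc_b$. Hence (2) and (3) can be checked on the lines $\pi^{-1}(x)$. In (2), the generators have the stated weights. Conversely, if $E$ has weights at most $e^\pm$ at $x^\pm$, then $R\Gamma(E)$ has weights at most $\max(e^+,e^--n_x)$, by the local cohomology sequence at $x^-$. Apply this to $E$ and $E(-1)$. Part (3) follows from the twists of
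\[
0\to\Oc(-2)\chi^{\mu_x}\to\Oc(-1)\chi^{m_x^+}\oplus\Oc(-1)\chi^{m_x^-}\to\Oc\to0.\qedhere
\]
\end{proof}

\subsection{Marking the periodic spectrum}
Write $2\rho=\sum\nu_j\alpha_j$, and choose general polynomials $f_j$ of degree $\nu_j$. For a large integer $R$, consider the curve
\begin{equation}\label{eq:curve}
q(t)=R^{-2\rho}\prod_jf_j(t)^{-\alpha_j}\in T.
\end{equation}
The coordinate $q_i$ has double poles at the roots of $f_i$, no other poles, and a double zero at infinity. Near a root of $f_i$, each $q_jq_i^{a_j/2}$ with $j\neq i$ is $R^{-2-a_j}$ times a unit. Fix a small $\delta$. The curve then lies in the union $\Omega$ of the following regions, which are invariant under the compact torus.
\begin{enumerate}
\item[$\circ$] The region $\Omega_0$, where all $|q_j|\leq\delta$.
\item[$\circ$] For each $i$, a region $\Omega_i$ where $|q_i|\geq\delta$, where Lemma \ref{lem:asym} applies with $\epsilon=O(R^{-2})$, and where $\re\bar g_x=-k_x\log R+O(1)$.
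\end{enumerate}

\begin{proposition}\label{prop:periodic}
For $R\gg0$, the configuration $g+2\pi\ii\ZZ$ is marked over $\Omega$ by cuts in $D^b([Z\times\CC^M/\CC^*])$. Raising the height by $2\pi$ tensors a cut by $\chi$. The marking is tame outside a set of codimension two.
\end{proposition}
\begin{proof}
Comparing \eqref{eq:gsmall} with \eqref{eq:gray} gives $\im(\gamma_{x^+}-\gamma_{x^-})\equiv\pi n_x$ modulo $2\pi$. Since $\rho$ has degree one on the fibers of every $\pi$, we can choose the $\gamma_w$ so that $\im\gamma_w-\pi(w\xi,\rho)$ is independent of $w$. For every $i$ we can then arrange
\begin{equation}\label{eq:labels}
g_x^+=g_{x^+},\qquad g_x^-=g_{x^-}-2\pi\ii m_x^-.
\end{equation}
On $\Omega_0$, label the point $g_w+2\pi\ii j$ by $(w,j)$ and use the weight marking. By \eqref{eq:gsmall} it is defined, and it transforms correctly under line bundles.

On $\Omega_i$, first omit the error term in \eqref{eq:gray}. For $|\arg q_i|<\pi$, label $g_x^\pm+2\pi\ii j$ by $(\pm,x,j)$. Take the cuts $\Uc(b,c)$, where $b_x$ and $c_x$ are the largest labels of sign $-$ and $+$ below the given height. Extend this to all values of $\arg q_i$ by twisting.

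We check (R) with Lemma \ref{lem:chart}(1). If $x\prec x'$ and $\varepsilon\leq\varepsilon'$, then $g_x^\varepsilon$ lies to the left of $g_{x'}^{\varepsilon'}$. Indeed, $d_n=4\sqrt{q_i}+O(1)$, while $\re(\bar g_{x'}-\bar g_x)$ is large. If $x=x'$, a crossing with nonzero morphisms has $\im d_{n_x}=\pm\pi n_x$. Then $\re d_{n_x}>0$ by \eqref{eq:image}, as required.

On the slit $\arg q_i=\pi$ we have $b-c\geq m^+$, and the labels seen from $\arg q_i=-\pi$ are $(c+\mu,b)$. So the cuts on the two sides agree by Lemma \ref{lem:chart}(3).

One crossing remains. When $q_i$ passes through $(-n_x^2/4,0)$, the point $(+,x,j)$ exchanges heights with $(-,x,j+m_x^+)$, which lies to its right. In their subquotient let $\Ac_0,\Ac_{-1},\Ac_{-2}$ be the steps coming from $\Oc,\Oc(-1),\Oc(-2)$. By Lemma \ref{lem:chart}(1), applied on the two sides, $(\Ac_{-1},\Ac_0)$ and $(\Ac_{-2},\Ac_{-1})$ are exceptional pairs with one morphism. The subquotient is thus the derived category of the $A_2$ quiver, and $(\Ac_0,\Ac_{-2})$ is its third exceptional pair. The intermediate cut is $\Ac_0$ when the left point is lower, and $\Ac_{-2}$ when the right point is lower. This is (R).

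Now restore the error term. Fix $K_1$ large, independently of $R$. For $|q_i|\geq K_1$ the last crossing does not occur, and the other inequalities hold with a margin, so the same cuts work. For $\delta\leq|q_i|\leq K_1$, points with different $x$ are far apart. The collisions for one $x$ are of type (b) at $q_i=-n_x^2/4$, and otherwise of type (a) by Lemma \ref{lem:node}. So Lemma \ref{lem:stab} applies to each $x$, uniformly in the translation $\bar g_x$. The markings agree at $|q_i|=K_1$ by construction, and at $|q_i|=\delta$ by Lemma \ref{lem:chart}(2) and \eqref{eq:labels}.

Finally, all ramification lies in the ranges $\delta\leq|q_i|\leq K_1$. Elsewhere Lemma \ref{lem:node} gives tameness, since distinct points of $\Sc_1$ over $q$ have distinct $dg$.
\end{proof}

\subsection{Marking the algebraic spectrum}

\begin{lemma}\label{lem:wrap}
Take a connected family of configurations in $\CC^*$. Suppose that their logarithms are continuously marked by cuts $\Uc(\phi)\subset D^b(\Vc)$, with $\Uc(\phi+2\pi)=\Uc(\phi)\otimes\omega_\Vc^{-1}$, and that one cut is of the form $\Uc_c$. Then restriction to $\wh V$ gives a continuous marking of the configurations. For $0\leq\phi'-\phi\leq2\pi$, the subcategory of the sector $\phi\leq\arg\leq\phi'$ is the image of $\Uc(\phi')\cap{}^\perp\Uc(\phi)$.
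\end{lemma}
\begin{proof}
Let $A,A'\in\Uc(\phi+2\pi)\cap{}^\perp\Uc(\phi)$. Up to shift, the morphisms $A\to A'$ with support in $V\times0$ are dual to $\Hom^\bullet(A',A\otimes\omega_\Vc)=0$. So restriction is fully faithful on this category.

For the cut $\Uc_c$, the category is a window by \eqref{eq:orth}, so restriction is an equivalence. This persists when the cut moves by one step. Indeed, if $(E_1,\dots,E_N)$ and $(E_2,\dots,E_{N+1})$ are exceptional and one is full, then both are full, and they differ by mutating the first object to the end. This mutation and (R) are exactly the rules for radial paths.
\end{proof}

\begin{proposition}\label{prop:hat}
For $M\gg0$ the spectrum of $\wh Z$ is marked, and it is tame outside a set of codimension two.
\end{proposition}
\begin{proof}
We mark it along the curve \eqref{eq:curve}, with $q_0=1$. We choose $R$ first, then $K\gg\log R$, and then $M$. We take the $f_j$ outside a set of measure zero, so that the curve is general for all $R$ and $M$. Remove from the curve a small disc around $t=\infty$ and the discs $|q_i|>K^2$. Call the compact remainder $C$.

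\emph{Step 1: the compact part.} For $q$ in a compact subset of $T$, the function $z$ has polynomial growth in $\sigma$, and it is bounded away from zero for bounded $\sigma$. Hence for $|q_0|=1$ all solutions of \eqref{eq:hat} have $\log|\sigma|=O(1/M)$. Put $\sigma=e^{\zeta/M}$. Then $(p/\sigma,q/\sigma^2)\in\Sc_1$ and $e^\zeta=q_0z$. In any bounded range of heights we get
\[
M\log(u/M)=\zeta+(p,2\rho)+O(1/M)\ \longrightarrow\ g+\log q_0+2\pi\ii\ZZ\qquad(M\to\infty).
\]
By generality, all the rotated curves $e^{-2\ii\phi\rho}C$ consist of tame parameters for $g$. We add to them one orbit of the compact torus near $t=\infty$, on which there are no collisions. Lemma \ref{lem:stab} and Proposition \ref{prop:periodic} then give cuts for $\log u$ near height zero.

Define $\Uc(\phi)$ as the cut of height zero at the parameter $(\log q-2\ii\phi\rho,\ \log q_0-\ii M\phi)$. By homogeneity these cuts mark all of $\log u$. Moreover $\Uc(\phi+2\pi)=\Uc(\phi)\otimes\Oc(2\rho)\chi^M$. So Lemma \ref{lem:wrap} marks $u$ over $C$, and over an orbit of the compact torus of $T\times\CC^*$.

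\emph{Step 2: the disc at infinity.} By \eqref{eq:gsmall}, each $w$ contributes $M+k_w$ almost equally spaced values, with
\[
(M+k_w)\log|u/M|=-k_w\log|t|+O(1).
\]
These are all the values, since $\sum k_w=0$. The $k_w$ are distinct, so there are no collisions, and the marking extends over the punctured disc.

\emph{Step 3: the discs $|q_i|\geq K^2$.} Put $v=\sqrt{q_i}$. By Lemma \ref{lem:asym} and Rouch\'e's theorem, there are holomorphic values labelled $(\pm,x,j)$, with $j$ taken modulo $M+k_x$, such that
\begin{gather*}
u=\pm2v+\sigma(M+k_x+o(1)),\\
(M+k_x)\log\sigma=\bar g_x-k_x\pm\tfrac12\pi\ii\mu_x+\log q_0+2\pi\ii j+o(1).
\end{gather*}
The errors are uniformly small for $R,K,M$ large. Again these are all the values. They lie near circles with centers $\pm2v$ and radii $M+\re\bar g_x$. Each sign thus occupies an annulus of width $O(\log R)$. By the weight marking and Lemma \ref{lem:wrap}, each sign separately is marked by $D^b(\wh Z')$.

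Rotate by homogeneity so that $v>0$. Let $\Dc_\theta^\pm\subset D^b(\wh Z')$ be the subcategories which these two markings attach to $\{\re u\geq\theta\}$. We claim that
\begin{equation}\label{eq:lip}
\Dc_\theta^-\otimes\Ec^\vee\subset\Dc_{\theta+1}^+.
\end{equation}
This is trivial if the first half-plane misses the negative annulus, or if the second contains the positive annulus. Otherwise, the first meets the negative annulus within a sector $|\arg|\leq\phi_-$, and the second contains the part of the positive annulus in a sector $|\arg|\leq\phi_+$, where
\[
\phi_+-\phi_-\geq\cos\phi_--\cos\phi_+\geq(4K-O(\log R))/M.
\]
By \eqref{eq:orth}, the category of a sector is defined by an interval of weights at each $x$. Up to $O(1)$, the endpoints are the same functions of the angle for both signs, with slope $M/2\pi$. The weights of $\Ec$ are bounded, so \eqref{eq:lip} follows.

By \eqref{eq:lip}, steps of opposite signs are orthogonal whenever they cross in the flag
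\begin{equation}\label{eq:straight}
\langle\pi^*\Dc_\theta^-\otimes\Oc(-1),\ \pi^*\Dc_\theta^+\rangle\subset D^b(\wh Z).
\end{equation}
Steps of equal sign cross as they do on $\wh Z'$. Hence \eqref{eq:straight} is a continuous marking on the universal cover of the punctured disc.

\emph{Step 4: the markings agree at $v=K$.} There, the cut of Step 1 at the angle $\phi$ is
\[
\Uc(b,c)\ \text{ for }|\phi|\leq\tfrac\pi2,\qquad\Uc(c,b-\mu)\otimes\Oc(1)\ \text{ for }\tfrac\pi2\leq\phi\leq\tfrac{3\pi}2.
\]
Here $b,c$ are the largest labels of argument at most $\phi$. Move the points onto their circles. Then slide them along the circles, keeping their order: the negative ones towards the leftmost point, and the positive ones towards the rightmost point.

The marking \eqref{eq:straight} stays continuous, because the sliding preserves \eqref{eq:lip}. So does the marking by the cuts above. To see this, consider the right half; the left half is symmetric. The radial order of the circles is unchanged. It is the order required by Lemma \ref{lem:chart}(1), except possibly for equal $x$ and $\phi$ near $\pm\pi/2$. There $\mp(b-c)$ is large, and the sliding increases it. So these steps remain orthogonal, and Lemma \ref{lem:chart}(3) continues to glue the two halves.

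At the end, the two signs form separate clusters. Both markings assign $\pi^*D^b(\wh Z')$, with its weight marking, to the positive cluster. They assign to the quotient the weight marking of the negative cluster, twisted by $\Oc(1)\otimes\det\Ec^\vee$ in one case and by $\Oc(-1)$ in the other. These agree up to shift by the Euler sequence. Hence the markings coincide.

\emph{Step 5: extension.} The marking is now fixed by the fundamental group of the punctured curve, and by that of a compact torus. Apply Lemma \ref{lem:zariski} to $(R^{\nu_j}f_j)_j$, with $\Delta$ enlarged by the coordinate hyperplanes. It shows that the loops of the curve, together with the scaling circle, generate all loops in the complement of $\Delta$ whose class lies in a certain sublattice of $\Pic\wh Z$. The compact torus supplies the other classes. So the marking extends to all of $T\times\CC^*$.

Every component of $\Delta$ meets the curve at a general point. Such a point is tame by Lemma \ref{lem:stab} if it lies on $C$, and by Lemma \ref{lem:node} otherwise.
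\end{proof}

\section{The semiorthogonal decomposition}

\subsection{Adding the line bundle}\label{sec:bundle}
From now on we use the coordinates $q=(q_0',q_1,q_2,\dots)$ for $\wh Z$. We extend $\Lc$ to $\wh Z$ so that $y^L$ multiplies $q_1,q_2$ by $y$ and fixes the other coordinates. We write $p_L$ for the derivative of $u$ in the direction $L$. Let $s$ be the coordinate corresponding to $\Oc(1)$ on $\Pc_{\wh Z}$. Consider the critical values, with respect to $y\in\CC^*$, of the branches of
\begin{equation}\label{eq:U}
U=u(qy^L)+\Lambda(y),\qquad\Lambda(y)=y+\frac ay+\frac s{y^2}.
\end{equation}
The critical equation is $y^3+p_Ly^2-ay=2s$. Give $y,a,s$ the degrees $1,2,3$, and give $q_1,q_2$ degree one. As before, homogeneity shows that we obtain a finite flat cover, of degree $3M|W|$. We call the function $U$ for $a=0$ the \emph{spectrum of $\Pc_{\wh Z}$}. The parameter $a$ is needed only for the next proof.

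\begin{proposition}\label{prop:bundle}
The spectrum of $\Pc_{\wh Z}$ is marked.
\end{proposition}
\begin{proof}
Put $\Dc=D^b(\wh Z)$, and let $\EE$ be the marking of Proposition \ref{prop:hat}. Any three consecutive twists $\Dc(j)$ decompose $D^b(\Pc_{\wh Z})$. By the Koszul complex, mutation through the next two twists takes $A(j)$ to a shift of $A\otimes\Lc^{-1}(j+3)$. Also $\Hom^\bullet(A(j),A'(j+1))=\Hom^\bullet(A,A')$. So two consecutive twists generate $\Dc\otimes D^b(A_2)$, where $A_2$ is the quiver.

For $a=0$, attach $\Dc(j)$ to the critical point of $\Lambda$ with $\log y=(\log2s+2\pi\ii j)/3$, along the radial path from its critical value $3y/2$. Equip it with the marking $\EE(\log q+L\log y)(j)$. By the Koszul relation this is consistent with $j\mapsto j+3$. It also transforms correctly under the loop in $s$.

Set $s=1$ and transport these data in $a$. Critical values collide only for $a^3=27$. As $a$ goes from $0$ to $3$, the critical points $j=1,2$ remain complex conjugate and tend to $\log y=\pi\ii$. Their values stay nonreal, in the left half-plane, until they meet. The third value is positive. So the monodromy around $a=3$ is the cube of the half twist on $\Dc\otimes D^b(A_2)$, which preserves our data. The other two roots are obtained by scaling and by the loop in $s$. Hence, for all $a^3\neq27$, each critical value of $\Lambda$ carries a component with a marking of $u(qy^L)$.

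Now take a general quadratic polynomial $a(t)$ and a general affine linear map $l(t)$. Let $q$ be obtained from $l(t)$ by the scaling which multiplies $u$ by $\epsilon$. Then $U=\Lambda+\epsilon\,u(ly^L)$. For small $\epsilon$, we mark this function along the curve. There are three kinds of regions.

Away from the punctures and from $a^3=27$, the values form three clusters. After rescaling, each converges to $u(ly^L)$, with $y$ a critical point of $\Lambda$. By generality only tame parameters occur, and Lemma \ref{lem:stab} applies.

Near a puncture there are no collisions. The three clusters stay apart, also at $t=\infty$. Indeed, there $u(ly^L)=O(t)$, while the differences of the critical values of $\Lambda$, and its second derivatives in $\log y$, have order at least $t$. Within a cluster, two branches $u',u''$ give critical values with difference
\begin{equation}\label{eq:diff}
\epsilon\int_0^1(u'-u'')(l\,y_\theta^L)\,d\theta,
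\end{equation}
where $y_\theta=y(1+O(\epsilon))$ is the critical point for $\theta u'+(1-\theta)u''$. The point $ly^L$ tends to a general point of a toric boundary divisor. There, by Puiseux's theorem, $u'-u''$ is a unit times a rational power of the equation of the divisor. So \eqref{eq:diff} equals $\epsilon(u'-u'')(ly^L)(1+O(\epsilon))$, which is nonzero.

Near a point with $a^3=27$, the values $u_k$ of $u(ly^L)$ are distinct. Rescale $t$ by $\epsilon^{2/3}$. After recentering and dividing by $\epsilon$, the two merging clusters converge to $\{u_k\pm\eta^{3/2}\}$, where $\eta$ is a coordinate. This configuration is marked by the tensor products of the objects of $\EE$ with those of the $A_2$ quiver, ordered by height. Indeed, a crossing in which both indices differ involves objects that are ordered oppositely in the two factors, hence orthogonal. The other crossings are the mutations of $A_2$. So Lemma \ref{lem:stab} applies for bounded $\eta$. For large $\eta$ the two clusters are apart, \eqref{eq:diff} excludes collisions, and the marking is the one already constructed.

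By Lemma \ref{lem:zariski}, the marking extends to all $(a,q)$ with $s=1$. By homogeneity, it only remains to check one loop in $s$. We have done so for $a=0$ and small $q$.
\end{proof}

We call \emph{spectrum of $Z$} the function $u=(p,2\rho)$ on $\Sc_0$. We call \emph{spectrum of $\Pc_Z$} the function
\begin{equation}\label{eq:PZ}
U=(p,2\rho)+\tfrac32y+\tfrac12p_L\quad\text{on}\quad\{(p,qy^L)\in\Sc_0,\ \ y^2(y+p_L)=2s\}.
\end{equation}
They are the limits of the previous spectra as $q_0'\to0$, and they extend continuously to the coordinate hyperplanes. Both have distinct values at general parameters. Indeed, the covers are generically reduced by Lemma \ref{lem:toda}, and the differential of a branch determines $p$ and $y$.

\begin{corollary}\label{cor:fiber}
The spectra of $Z$ and of $\Pc_Z$ are marked.
\end{corollary}
\begin{proof}
Fix the other parameters in general position and let $q_0'$ be small. By \eqref{eq:hat}, each limiting value $U_0$ splits into the values $U_0+M\sigma+O(\sigma^2)$, where $\sigma^M$ is $q_0'$ times a unit. By (M1) and (M2), its component is invariant under $\chi$, and has a full exceptional collection $E,E\chi,\dots,E\chi^{M-1}$.

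By Beilinson's theorem, $\Ec nd(E)$ pushes forward to $\Oc_{\PP^{M-1}}$. Likewise $\Hc om(E',E)$ pushes forward to zero if $E'$ belongs to a later component. So the objects $E$ restrict to a full exceptional collection on a fiber. Restriction preserves exceptional pairs and twists, hence gives a marking.
\end{proof}

In particular we recover the existence of full exceptional collections on $Z$, which is due to Samokhin and van der Kallen \cite{svdk}. What we need is their monodromy.

\subsection{Degenerating towards the two contractions}\label{sec:degenerate}
We say that a subcategory is \emph{$B$-linear} if it is stable under tensoring by $D^b(B)$. Recall that for $B$ connected, $D^b(B)$ has no nontrivial $B$-linear decomposition, because the components would have disjoint supports.

\begin{lemma}\label{lem:center}
Let $V\xrightarrow{\pi}\PP\to B$ be either a $\PP^{m-1}$-bundle with $\pi$ the identity, or $\Pc_F\to\ov X_i\to B_i$ with $m=2r_i+1$. Let $D\subset V$ be all of $V$ in the first case, and the divisor at infinity in the second. Let $\Nc\subset D^b(V)$ be nonzero, admissible and $B$-linear, with $\Nc,\Nc(1),\dots,\Nc(m-1)$ semiorthogonal. Then $\Nc=\Kc\otimes D^b(B)$ for an object $\Kc$ such that $\pi_*\Ec nd(\Kc)=\Oc$ and $\Kc|_D\simeq\Oc(j)$ for some $j$.
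\end{lemma}
\begin{proof}
For $E,E'\in\Nc$, semiorthogonality says that $\pi_*\Hc om(E,E')$ is pulled back from $B$. Since $\pi$ is an isomorphism near $D$, restriction to $D$ is fully faithful on $\Nc$. Moreover, on each fiber of $D\to B$, the object $E^\vee\otimes E'$ is a sum of shifts of $\Oc$.

Taking $E=E'$, we see that the derived fibers of $E$ have constant total dimension along such a fiber. So its cohomology sheaves there are locally free, and the $\Hc om$ bundles between them are trivial. A bundle with trivial $\Ec nd$ is a sum of copies of one line bundle. Hence, on the fiber, all objects of $\Nc$ are sums of shifts of a single $\Oc(j)$.

The integer $j$ is locally constant on the support of each object. So $\Nc$ is a direct sum of categories $\Nc_j$, and $E\mapsto E|_D(-j)$ identifies $\Nc_j$ with an admissible $B$-linear subcategory of $D^b(B)$. That subcategory is zero or everything. Thus exactly one $\Nc_j$ is nonzero, and we let $\Kc$ correspond to $\Oc_B$.
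\end{proof}

For a set of nodes $J$, let $q_J$ denote a general parameter with $q_j=0$ for $j\notin J$. Over it, $\Sc_0$ is set-theoretically the corresponding variety for the Levi factor. So $u$ has $|W_J|$ distinct values there. If $J\subset I$ and $s=0$, then $p_L=y=0$ in \eqref{eq:PZ}, and $U$ has the same values.

\begin{lemma}\label{lem:levi}
Let $J$ belong to the chain \eqref{eq:chain}, and let $u_J$ be a value over $q_J$.
\begin{enumerate}
\item Its components in $D^b(Z)$ and $D^b(\Pc_Z)$ are equivalent to $D^b(G/P_J)$ and $D^b(\Pc_{G/P_J})$, through functors of the form $A\mapsto\Kc\otimes A$.
\item Let $J'=J\cup\{j\}$ be the next set in the chain, or let $J=I$ and $j\in\{1,2\}$. Let $\PP^{m-1}$ be the fiber of $G/P_J\to G/P_{J'}$. For small $q_j$, the value $u_J$ splits into the $m$ values $u_J+\varphi(q_j^{1/m})$, where $\varphi$ is holomorphic, $\varphi(0)=0$ and $\varphi'(0)\neq0$.
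\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction, (1) being trivial for $J=\emptyset$. Assume (1) for $J$. The value $u_J$ splits into $m=|W_{J'}/W_J|$ values, since this is the local degree of $\mathfrak h/W_J\to\mathfrak h/W_{J'}$ at the origin. Subtract their mean, and let $\kappa$ be the smallest exponent in their Puiseux expansions in $q_j$. Grouping them by the coefficient of $q_j^\kappa$ gives a nontrivial semiorthogonal decomposition of $D^b(G/P_J)$. It is $G/P_{J'}$-linear by (M1).

Choose $k>0$ with $k\kappa$ integral. The $k$-fold loop in $q_j$ turns the groups $k\kappa$ times, so it acts on them by that power of the Serre functor. It also acts by $\Oc(-k\omega_j)$. The components are therefore invariant under the class $k\omega_j+k\kappa K_{G/P_J}$, whose degree on the fibers is $k(1-m\kappa)$. If this degree were nonzero, they would be invariant under an ample line bundle, hence $G/P_J$-linear, which is impossible. So $\kappa=1/m$. The $m$ values then form one Puiseux cycle, which proves (2).

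If $J'\subset I$, then (M1), (M2) and Lemma \ref{lem:center} give (1) for $J'$ along radial paths. Other paths change the components by linear mutation functors, which preserve the statement.
\end{proof}

\begin{proposition}\label{prop:flip}
There is a semiorthogonal decomposition
\[
D^b(\ov X_2)=\langle\Phi D^b(\ov X_1),E_1,\dots,E_m\rangle,\qquad m=e(B_2)-e(B_1),
\]
where the $E_j$ are exceptional and supported on $B_2$. The fully faithful functor $\Phi$ is the composition of $\Kc_1\otimes\pi_1^*(-)$, of mutations through exceptional objects supported on $F\subset\Pc_F$, and of $\pi_{2*}(\Kc_2^\vee\otimes-)$. The objects $\Kc_i$ are exceptional, and trivial on the divisor at infinity.
\end{proposition}
\begin{proof}
Fix a general $q_I$ and a value $u_I$ over it. For $(q_1,q_2,s)$ near the origin, the values of \eqref{eq:PZ} near $u_I$ are marked by $D^b(\Pc_F)$, by Lemma \ref{lem:levi}(1). We study this family on the hyperplane $s=0$.

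\emph{The two axes.} Let $q_1=0$, let $q_2\neq0$ be small, and put $r=r_1$ and $\eta^r=q_2y$. By Lemma \ref{lem:levi}(2), for $s\neq0$ our values are the critical values of
\[
u_I+\varphi(\eta)+\eta^r/q_2+sq_2^2\,\eta^{-2r}.
\]
As $s\to0$, there are $r-1$ critical points with nonzero limits, and their values stay away from $u_I$. The other $2r+1$ tend to zero. Their values are asymptotic to a regular polygon around $u_I$, which the loop in $s$ turns by one step.

Let $\Hc_1$ be the component of $u_I$ at $(0,q_2,0)$. By (M1) and (M2) it equals $\langle\Nc,\dots,\Nc(2r)\rangle$, with $\Nc$ linear over $B_1$. By Lemma \ref{lem:center}, $\Hc_1$ is the image of a fully faithful functor $\Kc_1\otimes\pi_1^*(-)$ on $D^b(\ov X_1)$. After a twist, $\Kc_1$ is trivial at infinity. In the same way, the component $\Hc_2$ of $u_I$ at $(q_1,0,0)$ is $\Kc_2\otimes\pi_2^*D^b(\ov X_2)$.

\emph{General points.} At $(q_1,q_2,0)$, the solutions of \eqref{eq:PZ} are of two kinds. Those with $y=0$ in our cluster all have the value $u_I$. Those with $y=-p_L\neq0$ form, as all the $q_j$ vary, an open subset of the smooth variety $\Sc_0|_T$. So they are reduced over general parameters. On them $dU=(p,d\log q)$. Hence their values are generically distinct. They also differ from $u_I$, which is constant in the direction $L$, while $p_L\neq0$.

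Consequently, at a general point of $s=0$, the decomposition consists of one component $\Hc$, attached to $u_I$, and of exceptional objects. The set of general points is connected, so $\Hc$ changes only by mutations through these objects. Near the two axes we find that $\Hc_1$ and $\Hc_2$ are each generated by a mutation of $\Hc$ and by some exceptional objects.

By (M1), each of these objects $E$ is invariant under $\Oc(1)$ up to shift. So $\Hom^\bullet(E,E(2n))$ is one-dimensional for all $n$. The bundle $\Oc(2)$ defines the contraction of $\Pc_F$ onto the projective cone over $F$. Thus the pushforward of $\Ec nd(E)$ to the cone has finite support, and $E$ is supported over that finite set. An exceptional object is rigid, so its support is $G$-invariant. Hence the support of $E$ is the fiber $F$ over the vertex.

\emph{No exceptional object occurs in $\Hc_1$.} We use an argument of Kawatani and Okawa \cite{ko}. Such an object would give an exceptional $E\in D^b(\ov X_1)$ with support $B_1$. For $x\in B_1$, consider the triangle $A\to\Oc_x\to A'\to A[1]$, where $A=\Hom^\bullet(E,\Oc_x)\otimes E\neq0$ and $A'\in E^\perp$. By Serre duality $\Hom^\bullet(A',A\otimes\omega_{\ov X_1})=0$. Choose a section of $\omega_{X_1}$ which does not vanish at $x$. Composing with it shows that $A'\to A[1]$ vanishes near $x$. So near $x$ the object $A$ is a summand of $\Oc_x$, although its support is $B_1$. This is a contradiction.

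Thus $\Hc\simeq\Hc_1\simeq D^b(\ov X_1)$. Mutating the exceptional objects of $\Hc_2$ to the right gives the decomposition. Finally, $K_0(\ov X_i)$ has rank $(2r_i+1)e(B_i)=2e(F)+e(B_i)$, which gives $m$.
\end{proof}

\subsection{From the local models to the zero loci}\label{sec:potential}

\begin{theorem}\label{thm:main}
Let $F$ be a generalized homogeneous roof, with $\PP^{r_i-1}$-bundle structures $h_i:F\to B_i$ and $r_1\geq r_2$. Let $S\in H^0(F,\Oc(1,1))$ be a section such that each $Y_i=Z(h_{i*}S)$ is empty or has codimension $r_i$. Then there are a fully faithful functor $\Psi:D^b(Y_1)\to D^b(Y_2)$ and exceptional objects $E_1,\dots,E_m$ such that
\[
D^b(Y_2)=\langle\Psi D^b(Y_1),E_1,\dots,E_m\rangle,\qquad m=e(B_2)-e(B_1).
\]
\end{theorem}
\begin{proof}
Let $\CC^*$ scale the fibers of $\Lc^{-1}$. The stabilizers at infinity act trivially on all the exceptional objects on $\Pc_F$ used in Proposition \ref{prop:flip}. So these descend to the coarse space, which is a $\PP^1$-bundle over $F$. An exceptional object on a smooth projective $\CC^*$-variety admits a linearization \cite[Lemma 2.2]{pol}. Hence all the functors in Proposition \ref{prop:flip} are equivariant. They are also linear over the cone, so they restrict to the open parts.

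The section $S$ defines a function $f$ of weight one on the affine cone, hence on $X_1$ and $X_2$. Full faithfulness and generation can be tested after forgetting the action. We obtain a semiorthogonal decomposition of dg categories, linear over $[\mathbb A^1/\CC^*]$ through $f$:
\begin{equation}\label{eq:equiv}
D^b([X_2/\CC^*])=\langle D^b([X_1/\CC^*]),\Ac_1,\dots,\Ac_m\rangle.
\end{equation}
Each $\Ac_j$ is generated by the twists of an object whose nonequivariant derived endomorphism algebra is $\CC$. So it is $D^b([\mathrm{pt}/\CC^*])$, with the point mapping to $0\in\mathbb A^1$.

For such a linear category $\Ac$, consider the modules in $\Ac$ over the Koszul algebra of $f$. Let $\operatorname{MF}(\Ac)$ be their quotient by the thick subcategory generated by the induced modules. The projection functors of a linear decomposition, and their triangles, act on modules and preserve induced ones. So $\operatorname{MF}$ carries \eqref{eq:equiv} to a semiorthogonal decomposition.

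For $\Ac=D^b([X/\CC^*])$, the modules are the coherent complexes on the derived zero fiber of $f$, and the induced modules generate the perfect complexes. So $\operatorname{MF}(\Ac)$ is the graded singularity category of that fiber. Kn\"orrer periodicity \cite{isik,ship} states that, for the total space of a vector bundle and the function given by a regular section of its dual, this category is the derived category of the zero locus. Thus $\operatorname{MF}(D^b([X_i/\CC^*]))\simeq D^b(Y_i)$. The case of the zero bundle over a point, which is Koszul duality for one exterior variable, gives $\operatorname{MF}(\Ac_j)\simeq D^b(\mathrm{pt})$. The theorem follows.
\end{proof}

\begin{remark}
The mutations in \cite{lx1,lx2,ram} are explicit. Ours are determined by a path in the parameter space of the spectrum, and we do not obtain closed formulas for $\Psi$ or for the $E_j$. In exchange, the argument needs no computation specific to a Dynkin type, apart from the chain \eqref{eq:chain}. It does use homogeneity, and we make no claim about roofs which are not homogeneous.
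\end{remark}

\subsection{Examples}

\subsubsection{Type $A$}
For $F(k,k+1,n)$ with $n\geq2k+1$, the varieties $Y_1$ and $Y_2$ are cut out by $\mathcal Q^\vee(2)$ on $G(k,n)$ and by $\Uc(2)$ on $G(k+1,n)$, where $\Uc$ and $\mathcal Q$ are the tautological bundles. Here $m=\binom n{k+1}-\binom nk$.

For $F(2,3,6)$, it is conjectured in \cite{fkmr} that the derived category of the fourfold $Y_1$ embeds in that of the Fano sixfold $Y_2$. Theorem \ref{thm:main} gives this embedding, with a complement of five exceptional objects. This agrees with the Hodge diamonds computed there, which give $e(Y_1)=3649$ and $e(Y_2)=3654$.

\subsubsection{Types $B$ and $C$}
For $OF(n-1,n,2n+1)$ the complement has length $(n-2)2^{n-1}$. For $IF(k-1,k,2n)$ it has length $\big|2^k\binom nk-2^{k-1}\binom n{k-1}\big|$.

For $OF(1,3,7)$ and general $S$, the variety $Y_1$ is a curve of genus $7$, the variety $Y_2$ is a Fano threefold of degree $12$, and $m=2$. This is the shape of Kuznetsov's decomposition \cite{kuzv12}.

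\begin{thebibliography}{99}
\bibitem{bon} A. Bondal, \emph{Representations of associative algebras and coherent sheaves}, Math. USSR-Izv. 34 (1990).
\bibitem{dhkr} W. Donovan, W. Hara, M. Kapustka, M. Rampazzo, \emph{Window categories for a simple $9$-fold flop of Grassmannian type}, arXiv:2510.06184.
\bibitem{dub} B. Dubrovin, \emph{Geometry and analytic theory of Frobenius manifolds}, Proc. ICM Berlin, 1998.
\bibitem{fkmr} E. Fatighenti, M. Kapustka, G. Mongardi, M. Rampazzo, \emph{The generalized roof $F(1,2,n)$: Hodge structures and derived categories}, arXiv preprint, October 2021.
\bibitem{ggi} S. Galkin, V. Golyshev, H. Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).
\bibitem{gk} A. Givental, B. Kim, \emph{Quantum cohomology of flag manifolds and Toda lattices}, Comm. Math. Phys. 168 (1995).
\bibitem{hl} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).
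\bibitem{nmmp} D. Halpern-Leistner, \emph{The noncommutative minimal model program}, arXiv:2301.13168.
\bibitem{zar} H. Hamm, L\^e D. T., \emph{Un th\'eor\`eme de Zariski du type de Lefschetz}, Ann. Sci. \'Ec. Norm. Sup\'er. 6 (1973).
\bibitem{hkls} J. Hu, H.-Z. Ke, C. Li, Z. Su, \emph{Gamma conjecture II via global Gamma-I}, arXiv:2606.07418.
\bibitem{iri} H. Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).
\bibitem{ik} H. Iritani, Y. Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.
\bibitem{isik} M. U. Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).
\bibitem{kan} A. Kanemitsu, \emph{Mukai pairs and simple $K$-equivalence}, Math. Z. 302 (2022).
\bibitem{kr1} M. Kapustka, M. Rampazzo, \emph{Torelli problem for Calabi--Yau threefolds with GLSM description}, Commun. Number Theory Phys. 13 (2019).
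\bibitem{kr2} M. Kapustka, M. Rampazzo, \emph{Mukai duality via roofs of projective bundles}, Bull. Lond. Math. Soc. 54 (2022).
\bibitem{ko} K. Kawatani, S. Okawa, \emph{Nonexistence of semiorthogonal decompositions and sections of the canonical bundle}, arXiv:1508.00564.
\bibitem{kim} B. Kim, \emph{Quantum cohomology of flag manifolds $G/B$ and quantum Toda lattices}, Ann. of Math. 149 (1999).
\bibitem{kos} B. Kostant, \emph{Flag manifold quantum cohomology, the Toda lattice, and the representation with highest weight $\rho$}, Selecta Math. 2 (1996).
\bibitem{kuzv12} A. Kuznetsov, \emph{Derived categories of Fano threefolds $V_{12}$}, Math. Notes 78 (2005).
\bibitem{kuzg2} A. Kuznetsov, \emph{Derived equivalence of Ito--Miura--Okawa--Ueda Calabi--Yau 3-folds}, J. Math. Soc. Japan 70 (2018).
\bibitem{ks} A. Kuznetsov, M. Smirnov, \emph{On residual categories for Grassmannians}, Proc. Lond. Math. Soc. 120 (2020).
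\bibitem{lx1} N. C. Leung, Y. Xie, \emph{DK conjecture for some $K$-inequivalences from Grassmannians}, arXiv:1911.07715.
\bibitem{lx2} N. C. Leung, Y. Xie, \emph{On derived categories of generalized Grassmannian flips}, arXiv:2309.11136.
\bibitem{pol} A. Polishchuk, \emph{$K$-theoretic exceptional collections at roots of unity}, J. K-Theory 7 (2011); arXiv:0809.1194.
\bibitem{ram} M. Rampazzo, \emph{Fano fibrations and DK conjecture for relative Grassmann flips}, arXiv:2403.10393.
\bibitem{rie} K. Rietsch, \emph{A mirror symmetric construction of $qH_T^*(G/P)_{(q)}$}, Adv. Math. 217 (2008).
\bibitem{svdk} A. Samokhin, W. van der Kallen, \emph{Highest weight category structures on $rep(B)$ and full exceptional collections on generalized flag varieties over $\ZZ$}, arXiv:2407.13653.
\bibitem{ship} I. Shipman, \emph{A geometric approach to Orlov's theorem}, Compos. Math. 148 (2012).
\end{thebibliography}

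\end{document}
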